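\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,a4wide}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\sfd}{\mathsf{d}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\KK}{\mathscr{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\lip}{lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Strong displacement convexity and the uniqueness of the Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
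We give a necessary and sufficient Eulerian condition for strong displacement convexity under a lower Ricci bound. On an arbitrary $\mathrm{CD}(\lambda,\infty)$ space, the entropy is $\lambda$-convex along every Wasserstein geodesic of absolutely continuous measures if and only if the Laplacian, which may be nonlinear, is single-valued. In finite dimension the same condition characterizes convexity along all geodesics, for the entropy and, in nonnegative curvature, for the whole McCann class. In infinite dimension a compact example shows that singular measures cannot be admitted. The main tool is a dimension-free construction of Kantorovich potentials with bounded Laplacian.
\end{abstract}

\section{Introduction}

We ask on which spaces with a lower Ricci bound the functionals
\begin{equation}\label{E}
\EE(\mu):=\int_X e(\rho)\,\d\mm+e'(\infty)\,\mu^\perp(X),\qquad \mu=\rho\,\mm+\mu^\perp,
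\end{equation}
are convex along all Wasserstein geodesics, and not just along well chosen ones. Throughout, $(X,\sfd)$ is a complete separable metric space and $\mm$ is a Borel measure with full support, finite on bounded sets. The function $e:[0,\infty)\to\R$ is continuous and convex, with $e(0)=0$. It satisfies the \textsc{McCann} conditions \cite{Mc} in dimension $N$ if
\begin{equation}\label{Mc}
\Psi(r):=r^Ne(r^{-N})\quad\text{is convex and nonincreasing on }(0,\infty).
\end{equation}
For $e(\rho)=\rho\log\rho$ we write $\Ent$ in place of $\EE$.

\paragraph{Weak and strong displacement convexity.}
The space satisfies the condition $\mathrm{CD}(\lambda,\infty)$ \cite{St,LV} if any two measures of finite entropy in $(\PP_2(X),W_2)$ are joined by \emph{some} geodesic $(\mu_s)_{s\in[0,1]}$ with
\begin{equation}\label{conv}
\Ent(\mu_s)\le(1-s)\Ent(\mu_0)+s\Ent(\mu_1)-\frac\lambda2s(1-s)W_2^2(\mu_0,\mu_1).
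\end{equation}
The entropy is \emph{strongly} displacement $\lambda$-convex if \eqref{conv} holds along \emph{every} geodesic. For $1<N<\infty$, the condition $\mathrm{CD}(K,N)$ of \cite{St} provides, for absolutely continuous endpoints, a geodesic $\mu_s=\rho_s\mm$ and an optimal coupling $\sigma$ with
\begin{equation}\label{CDN}
\int\rho_s^{1-1/N}\d\mm\ge\int\Big(\tau^{(1-s)}_{K,N}(\sfd(x,y))\rho_0(x)^{-1/N}+\tau^{(s)}_{K,N}(\sfd(x,y))\rho_1(y)^{-1/N}\Big)\d\sigma .
\end{equation}
We only need to know that such spaces are proper, that $\tau^{(s)}_{0,N}=s$, and that for $0<s<1$ the coefficient $\tau^{(s)}_{K,N}$ has a positive lower bound on bounded sets.

On a compact $n$-dimensional Riemannian manifold, (I) $\mathrm{Ric}\ge0$ makes every functional satisfying \eqref{Mc} with $N=n$ strongly displacement convex, and (II) $\mathrm{Ric}\ge\lambda$ makes $\Ent$ strongly displacement $\lambda$-convex \cite{CMS,vRS,LV,FV}. This is Theorem 1.1 of \textsc{Daneri-Savar\'e} \cite{DS}, who derived it from an Evolution Variational Inequality. It is false for general $\mathrm{CD}$ spaces, for instance for $\R^2$ with the maximum norm.

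Two kinds of additional assumptions are known to restore it. The first is that the Laplacian is \emph{linear}. Then the argument of \cite{DS} applies, by \cite{AGS2,AGMR}; see \cite{EKS,AMS} for finite $N$. The second is a non-branching assumption on geodesics in finite dimension \cite[Chapter 30]{V}, \cite{CM}, which covers Finsler manifolds \cite{O}. In the opposite direction, \textsc{Rajala-Sturm} \cite{RS} showed that strong convexity yields optimal maps and makes the space \emph{essentially non-branching}: optimal geodesic plans between absolutely continuous measures are concentrated on sets of non-branching geodesics.

We show that what matters about the Laplacian is its uniqueness. Let $\Ch$ be the Cheeger energy, a convex functional on $L^2(\mm)$. We say that \emph{the Laplacian is single-valued} if the subdifferential $\partial\Ch(u)$ has at most one element for every $u\in L^2(\mm)$. Our main result requires no compactness and no bound on the dimension.

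\begin{theorem}\label{main}
On a $\mathrm{CD}(\lambda,\infty)$ space the following properties are equivalent.
\begin{enumerate}
\item[\rm(a)] The Laplacian is single-valued.
\item[\rm(b)] Inequality \eqref{conv} holds along every geodesic made of absolutely continuous measures.
\item[\rm(c)] Every optimal coupling between absolutely continuous measures of $\PP_2(X)$ is induced by a map.
\end{enumerate}
\end{theorem}

In finite dimension singular measures can be included, and both parts of the theorem of \cite{DS} become equivalences.

\begin{theorem}\label{finite}
Let $X$ satisfy $\mathrm{CD}(\lambda,\infty)$, and also $\mathrm{CD}(K,N)$ for some $K\in\R$ and $N\in(1,\infty)$.

$\mathrm{(I)}$ Let $K=\lambda=0$. The Laplacian is single-valued if and only if every functional \eqref{E} satisfying \eqref{Mc} is convex along every geodesic with compactly supported endpoints.

$\mathrm{(II)}$ The Laplacian is single-valued if and only if $\Ent$ is strongly displacement $\lambda$-convex, and if and only if $X$ is essentially non-branching.
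\end{theorem}

It is natural to hope that (II) holds for $N=\infty$ too. It does not.

\begin{theorem}\label{example}
There is a compact $\mathrm{CD}(0,\infty)$ space with single-valued Laplacian in which two measures with bounded densities are joined by a geodesic that is singular at every time $s\in(0,1)$.
\end{theorem}

\begin{remark}
Property (a) holds whenever $t\mapsto\Ch(u+tk)$ is differentiable for all Sobolev functions $u,k$. This includes Riemannian manifolds, $\mathrm{RCD}$ spaces, and the infinitesimally strictly convex spaces of \cite{G15}. The converse fails, see Remark \ref{corner}. For convexity along singular geodesics in infinite dimension, (a) is necessary but not sufficient, and we do not give an exact criterion.
\end{remark}

\paragraph{Method of proof: a single Laplacian for both halves of a geodesic.}
No Evolution Variational Inequality is available here. We replace it by three steps.
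\begin{enumerate}
\item We bound the change of entropy along a transport with potential $u$ by a Laplacian of $u$. If this Laplacian is bounded and unique, the bound holds for \emph{every} such transport between bounded densities.
\item Without a dimension bound there is no Laplacian comparison theorem. We show that, after an arbitrarily small part of the mass is discarded, an intermediate Kantorovich potential can still be chosen with bounded Laplacian. Step 1, applied towards both endpoints, then gives (b).
\item Conversely, (b) yields optimal maps. If a function had two Laplacians, the logarithmic Jacobian of its map would be controlled by their pointwise minimum, against the conservation of mass.
\end{enumerate}

\paragraph{Plan of the paper.}
Section 2 contains the model computation and the calculus we need. Sections 3, 4 and 5 carry out the three steps. Theorems \ref{finite} and \ref{example} are proved in Section 6. In Sections 2--5, $X$ is a $\mathrm{CD}(\lambda,\infty)$ space.

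\section{Laplacians and proximal measures in a metric setting}

\paragraph{The model computation.}
Let $\PP_b$ be the set of probability measures with bounded support and bounded density. For $u\in L^\infty(\mm)$, $\tau>0$ and $\nu\in\PP_b$, we call $\mu$ \emph{$(u,\tau)$-proximal to $\nu$} if it minimizes
\[
\GG_u(\mu):=\int u\,\d\mu+\frac1{2\tau}W_2^2(\mu,\nu)
\]
among the absolutely continuous measures of $\PP_2(X)$. In $\R^n$, for $u\in C_c^\infty$ and small $\tau$, this means $\nu=(\mathrm{id}+\tau\nabla u)_\#\mu$. Since $\log\det(I+\tau D^2u)\le\tau\Delta u$, we obtain
\begin{equation}\label{key}
\Ent(\mu)-\tau\int\ell\,\d\mu+\frac\lambda2W_2^2(\mu,\nu)\le\Ent(\nu)
\end{equation}
with $\ell=\Delta u$ and $\lambda=0$. Suppose that a point $\mu_s$ of a geodesic is $(u,s)$-proximal to $\mu_0$ and $(-u,1-s)$-proximal to $\mu_1$. If we add the two inequalities \eqref{key} with weights $1-s$ and $s$, the Laplacians cancel and \eqref{conv} remains.

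\paragraph{Sobolev calculus.}
The energy $\Ch$ is the $L^2$-relaxation of $\frac12\int(\lip u)^2\d\mm$, where $\lip u$ is the local Lipschitz constant of a Lipschitz function $u$. On its domain $W^{1,2}$ it equals $\frac12\int|Du|^2\d\mm$. We use the following facts from \cite[Sections 4--6]{AGS1} and \cite[Section 2.2]{G18}.
\begin{enumerate}
\item[(S1)] If $u_n\to u$ and $|Du_n|\rightharpoonup G$ in $L^2$, then $u\in W^{1,2}$ and $|Du|\le G$. For each bounded $u\in W^{1,2}$ there are uniformly bounded Lipschitz functions with $u_n\to u$ and $\lip u_n\to|Du|$ in $L^2$.
\item[(S2)] If $u\in W^{1,2}$ is Lipschitz, then $|Du|(x)\le\limsup_{y\to x}(u(x)-u(y))^+/\sfd(x,y)$ a.e.
\item[(S3)] $|Du|$ is the pointwise norm of a differential $\d u$ which is linear and local and obeys the chain and Leibniz rules.
\end{enumerate}
We call $\ell\in L^1+L^2$ \emph{a Laplacian} of $u\in W^{1,2}$ if
\begin{equation}\label{lap}
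-\int\ell k\,\d\mm\le\Ch(u+k)-\Ch(u)\qquad\forall\,k\in W^{1,2}\cap L^\infty.
\end{equation}
For $\ell\in L^2$ this says $-\ell\in\partial\Ch(u)$, by truncation of $k$. The next rules are variants of those in \cite[Section 4]{AGS1}.

\begin{lemma}\label{calc}
Let $\ell,\ell'$ be Laplacians of $u,u'$, and let $k,w\in W^{1,2}\cap L^\infty$, $w\ge0$, $\eps>0$.
\begin{enumerate}
\item[\rm(i)] $|\int\ell k\,\d\mm|\le\int|Du||Dk|\,\d\mm$.
\item[\rm(ii)] $-\eps\int\ell w^2\d\mm\le\int w\big(|D(u+\eps w)|^2-|Du|^2\big)\d\mm$.
\item[\rm(iii)] $\int\beta(u-u')(\ell-\ell')\,\d\mm\le0$ if $\beta$ is bounded, Lipschitz and nondecreasing, with $\beta(0)=0$.
\item[\rm(iv)] If $\beta$ is smooth and nondecreasing, $\beta(0)=0$, and $\beta',\beta''$ are bounded, then $\beta'(u)\ell+\beta''(u)|Du|^2$ is a Laplacian of $\beta(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\delta>0$ be small. For (i), test \eqref{lap} with $\pm\delta k$ and let $\delta\downarrow0$. For (ii), test with $\delta\eps w^2/2$ and apply the convexity of the squared norm to
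\[
\d(u+\delta\eps w^2/2)=(1-\delta w)\,\d u+\delta w\,\d(u+\eps w).
\]
For (iii), put $h=\delta\beta(u-u')$. Then $\d(u-h)$ and $\d(u'+h)$ are complementary convex combinations of $\d u$ and $\d u'$, so $\Ch(u-h)+\Ch(u'+h)\le\Ch(u)+\Ch(u')$. For (iv), write
\[
\d(u+\delta\beta'k)=\big(1+\delta\beta''k-\delta(\beta')^2\big)\d u+\delta\beta'\,\d(\beta(u)+k),
\]
with $\beta',\beta''$ evaluated at $u$. As $\delta\downarrow0$, \eqref{lap} gives
\[
-\int\big(\beta'\ell+\beta''|Du|^2\big)k\,\d\mm\le\int|D\beta(u)|\big(|D(\beta(u)+k)|-|D\beta(u)|\big)\d\mm\le\Ch(\beta(u)+k)-\Ch(\beta(u)).\qedhere
\]
\end{proof}

\paragraph{Plans, entropy and potentials.}
Each geodesic $(\mu_s)$ is the family of time marginals of an \emph{optimal plan} $\pi$, that is, a measure on geodesics $\gamma:[0,1]\to X$ whose endpoints are optimally coupled \cite{L}. A measure bounded by a multiple of an optimal plan or coupling is optimal as well.

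By the volume growth estimate of \cite[Part I, Theorem 4.24]{St}, $\exp(-V)\mm$ is a probability measure for some $V=c\,\sfd^2(\cdot,x_0)+c'$. Thus $\Ent(\mu)$ is the relative entropy with respect to this measure, minus $\int V\d\mu$. In particular it is lower semicontinuous on $\PP_2(X)$. If $\mu$ is concentrated on a ball $B$, then
\begin{equation}\label{Gibbs}
\Ent(\mu)=\sup\Big\{\int k\,\d\mu-\log\int_B\exp(k)\,\d\mm:\ k\text{ bounded and Borel}\Big\}.
\end{equation}

For a Lipschitz function $\chi$ on a bounded closed set $Y$, put
\[
Q_\tau\chi(x):=\inf_{y\in Y}\Big\{\chi(y)+\frac{\sfd^2(x,y)}{2\tau}\Big\},\qquad x\in X.
\]
The pairs $(x,y)$ that realize the infimum form the \emph{contact set}. If $\nu$ is concentrated on $Y$, then
\begin{equation}\label{dual}
\int Q_\tau\chi\,\d\mu-\int\chi\,\d\nu\le\frac1{2\tau}W_2^2(\mu,\nu).
\end{equation}
When equality holds we call $\chi$ a \emph{$\tau$-potential} for $(\mu,\nu)$. This happens exactly when some coupling is concentrated on the contact set, and then all optimal couplings are.

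If $\mu$ and $Y$ lie in a ball $B$, Kantorovich duality provides a potential in the set $\KK$ of $(\diam B/\tau)$-Lipschitz functions on $Y$ vanishing at a fixed point. This set is convex, and it is compact and metrizable for pointwise convergence. The left side of \eqref{dual} is concave and upper semicontinuous on $\KK$, and linear in the measures. So the minimax theorem \cite{F} lets us exchange $\max_{\KK}$ with a convex minimization in $\mu$ or in $\nu$.

\section{The entropy inequality for proximal measures}

We first prove \eqref{key} for a penalized problem, where it holds for every Laplacian. The estimate of the derivative of the entropy is modelled on the one in \cite{AGS2}.

\begin{lemma}\label{pen}
Let $u\in W^{1,2}\cap L^\infty$, $\nu\in\PP_b$ and $\tau,\eps>0$. The functional
\begin{equation}\label{Geps}
\GG_u(\mu)+\frac{2\eps}3\int\rho^{3/2}\d\mm,\qquad\mu=\rho\,\mm\in\PP_2(X),
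\end{equation}
has a unique minimizer $\mu$. It belongs to $\PP_b$ and satisfies \eqref{key} for every Laplacian $\ell$ of $u$. Its support lies in a ball depending only on $\nu$, $\tau$ and upper bounds for $\eps$ and $\|u\|_\infty$. Moreover, a measure $\mu\in\PP_b$ is the minimizer whenever
\begin{equation}\label{EL}
\mu=w^2\mm,\qquad\eps w=(-u-Q_\tau\chi)^+,\qquad\chi\text{ is a $\tau$-potential for }(\mu,\nu).
\end{equation}
\end{lemma}

\begin{proof}
\emph{Existence.} If \eqref{EL} holds, then $w^2$ minimizes $\rho\mapsto(u+Q_\tau\chi)\rho+\frac{2\eps}3\rho^{3/2}$ pointwise, so $\mu$ is a minimizer by \eqref{dual}. It is unique by strict convexity.

Let $Y=\supp\nu$ and let $B\supset Y$ be a ball. Among measures on $B$ the minimum is attained, by weak compactness in $L^{3/2}(B)$. The minimax theorem gives a saddle point $(\mu,\chi)$. After a constant is added to $\chi$, it satisfies \eqref{EL} on $B$. Since $\int_Yw^2\d\mm\le1$, at some point of $Y$ we have $Q_\tau\chi\ge-\|u\|_\infty-\eps\,\mm(Y)^{-1/2}$. Hence $\chi\ge-C$ and
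\[
Q_\tau\chi\ge\frac{\sfd^2(\cdot,Y)}{2\tau}-C,\qquad C:=\|u\|_\infty+\eps\,\mm(Y)^{-1/2}+\frac{(\diam Y)^2}{2\tau}.
\]
For large $B$, therefore, \eqref{EL} holds on all of $X$. We also obtain the bounds on the support and on the density.

\emph{Lipschitz functions.} Suppose that $u$ is Lipschitz, so that $w$ is Lipschitz too. Let $\pi$ represent a geodesic from $\mu_0=\mu$ to $\mu_1=\nu$ satisfying \eqref{conv}. Its curves stay in a ball $B'$. Choose $A>0$ with $|w(\gamma_s)-w(\gamma_0)|\le As/2$ along them, and put $w_s=\max(w,As)$. We have $\int_{B'}w_s^2\,\d\mm=1+O(s^2)$ and $\Ent(\mu)\le2\int\log w_s\,\d\mu$. Thus \eqref{Gibbs} gives
\begin{equation}\label{quot}
\frac{\Ent(\mu_s)-\Ent(\mu)}s\ge2\int\frac1s\log\frac{w_s(\gamma_s)}{w_s(\gamma_0)}\,\d\pi-O(s).
\end{equation}
The integrand is bounded in absolute value by $A/w(\gamma_0)$, which is $\pi$-integrable.

For $\pi$-a.e.\ $\gamma$ we have $w(\gamma_0)>0$, and $(\gamma_0,\gamma_1)$ is a contact pair. With $l=\sfd(\gamma_0,\gamma_1)$, it follows that
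\[
Q_\tau\chi(x)-Q_\tau\chi(\gamma_0)\le\frac{\sfd^2(x,\gamma_1)-l^2}{2\tau}\qquad\forall\,x\in X.
\]
Near $\gamma_0$ we have $u+\eps w=-Q_\tau\chi$, so (S2) gives $|D(u+\eps w)|(\gamma_0)\le l/\tau$. The choice $x=\gamma_s$ gives
\[
\liminf_{s\downarrow0}\eps\,\frac{w(\gamma_s)-w(\gamma_0)}s\ge\frac{l^2}\tau-l\lip u(\gamma_0)\ge\frac\tau2\Big(|D(u+\eps w)|^2-(\lip u)^2\Big)(\gamma_0).
\]
By Fatou's lemma in \eqref{quot}, and by \eqref{conv},
\begin{equation}\label{slope}
\Ent(\nu)-\Ent(\mu)-\frac\lambda2W_2^2(\mu,\nu)\ge\frac\tau\eps\int w\Big(|D(u+\eps w)|^2-(\lip u)^2\Big)\d\mm.
\end{equation}

\emph{Sobolev functions.} In general, take $u_n$ as in (S1), with minimizers $w_n^2\mm$. The $w_n$ are uniformly bounded and vanish outside a fixed ball $B$. So $w_n^2\mm$ is a minimizing sequence for \eqref{Geps}. As $r^{3/2}$ is uniformly convex on bounded intervals, $w_n\to w$ in $L^2$. Furthermore $u_n+\eps w_n=\max(u_n,-Q_\tau\chi_n)$, whence $|D(u_n+\eps w_n)|\le\lip u_n+C'1_B$ with $C'$ independent of $n$. By (S1), $w\in W^{1,2}$ and \eqref{slope} passes to the limit, with $|Du|$ in place of $\lip u$. Lemma \ref{calc}(ii) now yields \eqref{key}.
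\end{proof}

When $\eps\downarrow0$ we obtain one proximal measure satisfying \eqref{key}. Uniqueness of the Laplacian allows us to reach the others.

\begin{prop}\label{prox}
Let $u\in W^{1,2}\cap L^\infty$ have a Laplacian in $L^2\cap L^\infty$, and let $\nu\in\PP_b$, $\tau>0$.
\begin{enumerate}
\item[\rm(i)] Some measure with bounded support is $(u,\tau)$-proximal to $\nu$ and satisfies \eqref{key} for all bounded Laplacians of $u$.
\item[\rm(ii)] If $u$ has only one Laplacian $\ell$ in $L^2$, then every $\mu\in\PP_b$ that is $(u,\tau)$-proximal to $\nu$ satisfies \eqref{key}.
\end{enumerate}
\end{prop}

\begin{proof}
(i) As $\eps\downarrow0$, the minimizers of \eqref{Geps} stay in a fixed ball, and their entropies are bounded by \eqref{key}. A subsequence converges weakly in $L^1$, hence in $W_2$. The limit is proximal, because the infimum of $\GG_u$ can be computed on $\PP_b$. It satisfies \eqref{key} by lower semicontinuity.

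(ii) Given $h\in L^2\cap L^\infty$ and $t>0$, let $u_t=u+th_t$ be the minimizer of
\[
v\mapsto\Ch(v)+\frac1{2t}\|v-u-t(h-\ell)\|_2^2.
\]
Then $\ell_t:=\ell+h_t-h$ is a Laplacian of $u_t$. Lemma \ref{calc}(iii) gives $\int\beta(h_t)(h_t-h)\,\d\mm\le0$ for all admissible $\beta$. Therefore $\|h_t\|_\infty\le\|h\|_\infty$ and $\|h_t\|_2\le\|h\|_2$. If $\bar h$ is a weak limit point of $h_t$ as $t\downarrow0$, then $\ell+\bar h-h$ is a Laplacian of $u$, since the graph of $\partial\Ch$ is strongly-weakly closed. By uniqueness $\bar h=h$, and the bound on the norms gives
\begin{equation}\label{strong}
h_t\to h,\qquad\ell_t\to\ell\qquad\text{in }L^2,\text{ with uniform bounds in }L^\infty.
\end{equation}

Let $\mu_t$ be the minimizer of Lemma \ref{pen} for $u_t$ and $\eps=t^2$. There is a ball $B$, independent of $h$, which carries $\mu$ and, for small $t$, also $\mu_t$. By \eqref{key} the entropies of $\mu_t$ are bounded, so their densities are uniformly integrable. Hence \eqref{strong} allows us to replace $h_t,\ell_t$ by $h,\ell$ in integrals against $\mu_t$ and $\mu$, with error $o(1)$. The minimality of $\mu$ and of $\mu_t$ gives
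\[
0\le\GG_u(\mu_t)-\GG_u(\mu)\le-t\int h_t\,\d(\mu_t-\mu)+O(t^2).
\]
Consequently
\[
\int h\,\d(\mu_t-\mu)\le o(1),\qquad\tfrac12W_2^2(\mu_t,\nu)=\tfrac12W_2^2(\mu,\nu)-\tau\int u\,\d(\mu_t-\mu)+o(1).
\]
Now let $k$ be bounded and Borel, and choose $h=(\tau\ell+\lambda\tau u-k)1_B$. From \eqref{key} for $\mu_t$ and from \eqref{Gibbs},
\[
\Ent(\nu)\ge\int k\,\d\mu-\log\int_B\exp(k)\,\d\mm-\tau\int\ell\,\d\mu+\frac\lambda2W_2^2(\mu,\nu)-\int h\,\d(\mu_t-\mu)-o(1).
\]
Let $t\downarrow0$ and take the supremum over $k$.
\end{proof}

\section{Potentials with bounded Laplacian and the displacement $\lambda$-convexity of the entropy}

The next theorem supplies the function $u$ of the model computation. It does not assume (a). In finite dimension, \textsc{Gigli-Mosconi} \cite{GM} obtained intermediate potentials with bounded Laplacian from a double obstacle problem and the Laplacian comparison theorem. We keep their obstacle problem, but we have to change the obstacles.

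\begin{theorem}[Potentials with bounded Laplacian]\label{pot}
Let $s,\eta\in(0,1)$ and let $\pi$ be an optimal plan whose marginals $\mu_0,\mu_s,\mu_1$ belong to $\PP_b$. There are a Borel set $G$ with $\pi(G)>1-\eta$ and a function $u\in W^{1,2}\cap L^\infty$, having a Laplacian in $L^2\cap L^\infty$, with the following property. If $\hat\mu_r$ are the marginals of $\pi|_G/\pi(G)$, then $\hat\mu_s$ is $(u,s)$-proximal to $\hat\mu_0$ and $(-u,1-s)$-proximal to $\hat\mu_1$.
\end{theorem}

The obstacles come from the following lemma, in which $\log M$ takes over the role of the dimension. The correction $\tilde\chi-\chi$ is the pressure of a transport problem with a density constraint, as in \cite{DMSV}.

\begin{lemma}\label{lusin}
Let $Y$ be a closed set of positive measure in a ball $B$, let $\chi$ be Lipschitz on $Y$, and let $\tau>0$, $M>\mm(B)/\mm(Y)$. There is a Lipschitz function $\tilde\chi\ge\chi$ on $Y$ such that
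\begin{enumerate}
\item[\rm(i)] $\mm(\{\tilde\chi\ne\chi\})\le\mm(B)/M$;
\item[\rm(ii)] for every $\mu\in\PP_b$ concentrated on $B$ there is $\nu\in\PP_b$ concentrated on $Y$ such that $\tilde\chi$ is a $\tau$-potential for $(\mu,\nu)$ and $\Ent(\nu)\le\Ent(\mu)+\log M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider
\[
\int_BQ_\tau g\,\d\mm+\int_Y(\chi-g)\,\theta\,\d\mm,\qquad g\in\KK,\quad0\le\theta\le M,\quad\int_Y\theta\,\d\mm=\mm(B),
\]
to be maximized in $g$ and minimized in $\theta$. The set of densities is convex and weakly compact, so there is a saddle point $(g,\theta)$. The maximality of $g$ gives a coupling $\sigma$ of $\mm|_B$ and $\theta\mm$ concentrated on the contact set of $g$. The minimality of $\theta$ gives a constant $c$ such that $\theta=M$ a.e.\ on $\{g-c>\chi\}$ and $\theta=0$ a.e.\ on $\{g-c<\chi\}$.

Put $\tilde\chi=\max(\chi,g-c)$. Then (i) holds. Since $\tilde\chi\ge g-c$, with equality $\theta\mm$-a.e., $\sigma$ is also concentrated on the contact set of $\tilde\chi$. Given $\mu=\rho\mm$, let $\nu$ be the second marginal of $\rho(x)\sigma$. Then $\tilde\chi$ is a $\tau$-potential for $(\mu,\nu)$. The density of $\nu$ is $\theta\bar\rho$, where $\bar\rho(y)$ is the conditional mean of $\rho(x)$ given $y$ under $\sigma$. By Jensen's inequality,
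\[
\Ent(\nu)=\int\bar\rho\log\bar\rho\;\theta\,\d\mm+\int\log\theta\,\d\nu\le\Ent(\mu)+\log M.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{pot}]
Put $\tau_0=s$, $\tau_1=1-s$ and $Y_i=\supp\mu_i$. By duality there are Lipschitz functions $\chi_i$ on $Y_i$ with
\[
\chi_0(x)+\chi_1(y)+\tfrac12\sfd^2(x,y)\ge0,
\]
and with equality at $(\gamma_0,\gamma_1)$ for $\pi$-a.e.\ $\gamma$. Choose $H>0$ with $\chi_i\ge-H$, and a ball $B\supset Y_0\cup Y_1$ outside which $Q_{\tau_i}\chi_i\ge H$ for $i=0,1$. Apply Lemma \ref{lusin} to $(\chi_i,\tau_i)$. For large $M$ the set
\[
G:=\{\gamma:\ \tilde\chi_i(\gamma_i)=\chi_i(\gamma_i),\ i=0,1\}
\]
has $\pi(G)>1-\eta$. Put $\psi_i=Q_{\tau_i}\tilde\chi_i$. Since $\tilde\chi_i\ge\chi_i$ and $\sfd^2(x,y)\le\sfd^2(x,z)/\tau_0+\sfd^2(z,y)/\tau_1$, we have
\[
\psi_0+\psi_1\ge0,\qquad\psi_i\ge-H,\qquad\psi_i\ge H\text{ outside }B.
\]

For a constant $C$ to be chosen, let $u$ minimize
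\[
\Ch(v)+\frac12\|v\|_2^2+C\int\Big((v-\psi_1)^++(-v-\psi_0)^+\Big)\d\mm,\qquad v\in L^2.
\]
Truncation shows that $|u|\le H$. The last two terms are convex and continuous on $L^2$. By the sum rule for subdifferentials, $u$ has a Laplacian $\ell\in L^2$ with
\[
|\ell|\le C+H,\qquad\ell\ge C-H\ \text{ on }\{u>\psi_1\},\qquad-\ell\ge C-H\ \text{ on }\{-u>\psi_0\}.
\]

Suppose that $\{u>\psi_1\}$, which is contained in $B$, has positive measure. Choose $\eps>0$ so that $w=(u-\psi_1)^+/\eps$ defines a probability measure $\mu=w^2\mm$, and take $\nu$ from Lemma \ref{lusin}(ii). Then \eqref{EL} holds for the function $-u$, which has the Laplacian $-\ell$. Lemma \ref{pen} gives
\[
\tau_1(C-H)\le\tau_1\int\ell\,\d\mu\le\log M+\frac{|\lambda|}2(\diam B)^2.
\]
This is false for large $C$. The other obstacle is treated in the same way. Thus, for large $C$,
\[
-\psi_0\le u\le\psi_1\qquad\mm\text{-a.e.}
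\]

For $\pi$-a.e.\ $\gamma\in G$ we have $\psi_i(\gamma_s)\le\tilde\chi_i(\gamma_i)+\frac{\tau_i}2\sfd^2(\gamma_0,\gamma_1)$, and the two right-hand sides add up to zero. So both inequalities are equalities. As $\hat\mu_s\ll\mm$, it follows that $-\psi_0=u=\psi_1$ holds $\hat\mu_s$-a.e. For every absolutely continuous $\mu$, \eqref{dual} gives
\[
\int u\,\d\mu+\frac1{2\tau_0}W_2^2(\mu,\hat\mu_0)\ge\int(u+\psi_0)\,\d\mu-\int\tilde\chi_0\,\d\hat\mu_0\ge-\int\tilde\chi_0\,\d\hat\mu_0,
\]
with equality for $\mu=\hat\mu_s$. The same argument applies to $-u$ and $\hat\mu_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, {\rm(a)}$\Rightarrow${\rm(b)}]
Let $\pi$ represent the geodesic and fix $s\in(0,1)$. We may assume that the endpoints have finite entropy. After discarding an arbitrarily small part of $\pi$ and normalizing, the marginals at times $0,s,1$ belong to $\PP_b$. We then discard a further small part according to Theorem \ref{pot}. With $\hat W=W_2(\hat\mu_0,\hat\mu_1)$, Proposition \ref{prox}(ii) yields
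\begin{align*}
\Ent(\hat\mu_s)-s\int\ell\,\d\hat\mu_s+\tfrac\lambda2s^2\hat W^2&\le\Ent(\hat\mu_0),\\
\Ent(\hat\mu_s)+(1-s)\int\ell\,\d\hat\mu_s+\tfrac\lambda2(1-s)^2\hat W^2&\le\Ent(\hat\mu_1).
\end{align*}
These imply \eqref{conv} for the restricted plan. Let the discarded mass tend to zero. The three densities converge in $L^1$ and are bounded by twice the original ones. So the measures converge in $W_2$, and the entropies of the endpoints converge by dominated convergence. Lower semicontinuity at time $s$ concludes the proof.
\end{proof}

\section{Optimal maps and the uniqueness of the Laplacian}

Let $\sigma$ be an optimal coupling, with absolutely continuous first marginal, that is not induced by a map. Then it has a \emph{splitting}: two probability measures $\sigma^0,\sigma^1\le C\sigma$ with the same first marginal $\mu\in\PP_b$, whose second marginals $\nu^0,\nu^1$ have bounded supports at positive distance. Indeed, there are two balls $Y^0,Y^1$ at positive distance whose conditional probabilities $b_j(x)=\sigma_x(Y^j)$ are both positive on a set $A$ charged by the first marginal. We shrink $A$ so that it is bounded and the density is bounded on it, and we normalize $1_A(x)b_{1-j}(x)1_{Y^j}(y)\sigma$. If the second marginal of $\sigma$ is absolutely continuous too, a preliminary restriction gives $\nu^j\in\PP_b$.

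The idea of excluding a splitting through a jump of $\log2$ in the entropy is due to \cite{G12,RS}. The version below uses absolutely continuous geodesics only.

\begin{proof}[Proof of Theorem \ref{main}, {\rm(b)}$\Rightarrow${\rm(c)}]
Suppose there is a splitting with $\nu^j\in\PP_b$. Let $\pi^j$ represent a geodesic $(\mu^j_s)$ from $\mu$ to $\nu^j$ satisfying \eqref{conv}. The plan $\pi=\frac12(\pi^0+\pi^1)$ is optimal, as it has the same endpoint marginals and cost as $\frac12(\sigma^0+\sigma^1)$. Let $\mu_s$ be its marginals, and put
\begin{equation}\label{I}
I(s):=\tfrac12\Ent(\mu^0_s)+\tfrac12\Ent(\mu^1_s)-\Ent(\mu_s).
\end{equation}
This is the mean of the relative entropies of $\mu_s^0,\mu_s^1$ with respect to $\mu_s$. So $I(0)=0$ and $I(1)=\log2$. By (b), applied on subintervals, the three entropies are semiconvex in $s$. Being lower semicontinuous, they are continuous on $[0,1]$ and locally Lipschitz on $(0,1)$.

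Fix $s\in(0,1)$ at which all three are differentiable. Let $\check\pi^j$ follow $\pi^j$ up to time $s$, and continue with the conditional law of $\pi$ given $\gamma_s$. The mean $\check\pi$ of these two measures has the same time marginals and the same action as $\pi$. Hence $\check\pi$, $\check\pi^0$ and $\check\pi^1$ are optimal plans, with marginals of finite entropy.

Define $\check I$ from them as in \eqref{I}. Then $\check I=I$ on $[0,s]$. For $r>s$, the three marginals at time $r$ are the images of those at time $s$ under one Markov kernel. So $\check I(r)\le\check I(s)$ by Jensen's inequality. By (b), $r\mapsto\check I(r)+\Ent(\mu_r)$ is semiconvex, and therefore
\[
I'(s)=\check I'_-(s)\le\check I'_+(s)\le0.
\]
This holds for a.e.\ $s$, which contradicts $I(1)>I(0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, {\rm(c)}$\Rightarrow${\rm(a)}]
Suppose that (a) fails. By Lemma \ref{trunc} below, there is a bounded $u\ge0$ in $W^{1,2}$, with $S=\{u>0\}$ of finite measure, which has two different Laplacians $\ell_1,\ell_2\in L^1\cap L^\infty$. Since $|Du|\in L^1$, Lemma \ref{calc}(i) with $1$-Lipschitz cut-off functions gives $\int\ell_i\,\d\mm=0$. Hence
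\begin{equation}\label{neg}
\int\ell_*\,\d\mm<0,\qquad\ell_*:=\min(\ell_1,\ell_2).
\end{equation}

Fix $\tau>0$. The proximal measures of $\nu\in\PP_b$ correspond to the minimizers of $\int(u(x)+\sfd^2(x,y)/2\tau)\,\d\sigma$ among couplings with absolutely continuous first marginal and second marginal $\nu$. A minimizer exists by Proposition \ref{prox}(i). Each minimizer is an optimal coupling, so by (c) it is induced by a map in both directions. The mean of two minimizers is a minimizer, so there is only one. Restrictions of minimizers are again minimizers.

Exhausting $X$ by balls, we obtain a Borel map $T$, injective outside a null set, such that $T_\#\nu$ is the unique proximal measure of each $\nu\in\PP_b$, and $T$ is the optimal map. Comparing $T_\#\nu$ with $\nu$ itself, for every $\nu$, gives
\begin{equation}\label{move}
\frac{\sfd^2(y,Ty)}{2\tau}\le u(y)-u(Ty)\qquad\text{for a.e. }y.
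\end{equation}
Write $T_\#\mm=\rho\,\mm$. By \eqref{move}, $T$ is the identity a.e.\ outside $S$. By injectivity and absolute continuity, it maps almost all of $S$ into $S$. Thus $\rho=1$ outside $S$ and $\int_S\rho\,\d\mm=\mm(S)$.

Apply Proposition \ref{prox}(i) to $\nu=\mm|_A/\mm(A)$, for all bounded sets $A$ of positive measure. By injectivity, the density of $T_\#\nu$ at $Ty$ is $\rho(Ty)/\mm(A)$ for a.e.\ $y\in A$. Since $A$ is arbitrary, \eqref{key} becomes a pointwise inequality, valid for both $\ell_1$ and $\ell_2$. Together with \eqref{move} it gives
\[
\log\rho(Ty)\le\tau\ell_*(Ty)+|\lambda|\tau\big(u(y)-u(Ty)\big)\qquad\text{for a.e. }y.
\]
Outside $S$ this says $\ell_*\ge0$. Integrating over $S$ and using Jensen's inequality, we find
\[
0\le\int_S\rho\log\rho\,\d\mm\le\tau\int_S\ell_*\rho\,\d\mm+|\lambda|\tau\int_Su\,(1-\rho)\,\d\mm.
\]
The right side is $O(\tau)$, so $\rho\to1$ in $L^1(S)$ as $\tau\downarrow0$, by Pinsker's inequality. Dividing by $\tau$, we obtain $\int_S\ell_*\,\d\mm\ge0$ in the limit. This contradicts \eqref{neg}.
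\end{proof}

It remains to prove the truncation lemma. It uses no curvature assumption, and its $L^1$ estimate is of the type introduced in \cite{BS}.

\begin{lemma}\label{trunc}
If some $f\in W^{1,2}$ has two different Laplacians in $L^2$, then some bounded nonnegative $u\in W^{1,2}$ with $\mm(\{u>0\})<\infty$ has two different Laplacians in $L^1\cap L^\infty$.
\end{lemma}

\begin{proof}
Let $\zeta\ne0$ be the difference of the two Laplacians. By Lemma \ref{calc}(i) and (iv),
\[
\Big|\int\beta'(f)\,\zeta k\,\d\mm\Big|\le2\int\beta'(f)|Df||Dk|\,\d\mm.
\]
Let $\beta'$ decrease to $1_{\{0\}}$. Since $|Df|=0$ a.e.\ on $\{f=0\}$, we get $\zeta=0$ a.e.\ there. After replacing $f$ by $-f$ if needed, $\zeta$ is therefore nontrivial on $\{f>c\}$ for some $c>0$. Take a bounded $\beta$ as in Lemma \ref{calc}(iv), vanishing on $(-\infty,c]$ and with $\beta'>0$ on $(c,\infty)$. Then $g=\beta(f)$ is bounded and nonnegative, $\{g>0\}$ has finite measure, and $g$ has two different Laplacians in $L^1$.

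For $M>0$ let $u$ be the unique minimizer of
\[
\Phi(v):=\Ch(v)+M\|v-g\|_1+\tfrac12\|v-g\|_2^2.
\]
By truncation, $0\le u\le\|g\|_\infty$. Let $\ell\in L^1$ be any Laplacian of $g$, and let $[\,\cdot\,]_M$ denote truncation at $\pm M$. Put
\[
b_n(x,r):=\big[[\ell(x)]_M+nr\big]_M+r,\qquad\Phi_n(v):=\Ch(v)+\int\!\!\int_0^{v(x)-g(x)}b_n(x,r)\,\d r\,\d\mm(x).
\]
The functionals $\Phi_n$ are $1$-convex and lower semicontinuous on $L^2$, and they increase to $\Phi$. Their minimizers satisfy $\frac12\|u_k-u_n\|_2^2\le\min\Phi_k-\min\Phi_n$ for $k>n$. So they converge in $L^2$, and the limit is $u$.

The function $\ell_n=b_n(\cdot,u_n-g)$ is a Laplacian of $u_n$, and $\ell_n-[\ell]_M$ has the same sign as $u_n-g$. In Lemma \ref{calc}(iii), let $\beta$ tend to the sign function. We obtain
\[
\|\ell_n-[\ell]_M\|_1\le\|\ell-[\ell]_M\|_1.
\]
Since also $|\ell_n|\le M+|u_n-g|$, the sequence $\ell_n$ is bounded in $L^2$. A weak limit point $\ell'$ is a bounded Laplacian of $u$ with
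\[
\|\ell'-\ell\|_1\le2\|\ell-[\ell]_M\|_1.
\]
On $\{u\ne g\}$ we have $|\ell'|\ge M$, so this set has finite measure. Finally, $u$ does not depend on $\ell$. For large $M$, the two Laplacians of $g$ therefore produce two different Laplacians of $u$.
\end{proof}

\section{Singular measures in finite and infinite dimension}

\paragraph{Finite dimension and the McCann class.}
A dimension bound extends (c) to arbitrary targets. Under essential non-branching, the corresponding statement is in \cite{CM}.

\begin{lemma}\label{target}
Assume {\rm(c)} and $\mathrm{CD}(K,N)$ with $N<\infty$. Let $\pi$ be an optimal plan with marginals $\mu_s$.
\begin{enumerate}
\item[\rm(i)] If $\mu_s\ll\mm$ for some $s\in[0,1]$, then $\gamma$ is $\pi$-a.e.\ a function of $\gamma_s$.
\item[\rm(ii)] If $\mu_0\ll\mm$, then $\pi$ is the only optimal plan from $\mu_0$ to $\mu_1$, and $\mu_s\ll\mm$ for all $s<1$.
\end{enumerate}
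\end{lemma}

\begin{proof}
We start with an observation.
\begin{itemize}
\item[$(*)$] If $\mu\in\PP_b$, $\nu$ has bounded support and $t\in(0,1)$, then some optimal plan from $\mu$ to $\nu$ has a marginal at time $t$ that is not singular.
\end{itemize}
To see this, approximate $\nu$ by measures of $\PP_b$ supported in a fixed ball. Inequality \eqref{CDN} gives a uniform positive lower bound for $\int\rho_t^{1-1/N}\d\mm$. This functional is weakly upper semicontinuous on the probability measures of a compact set \cite{St,LV}. Since $X$ is proper, a limit plan has the required property.

Next we show that an optimal coupling with absolutely continuous first marginal is induced by a map. Otherwise take a splitting $\sigma^0,\sigma^1$. Choose $t<1$ so close to $1$ that geodesics from $\supp\mu$ to $\supp\nu^0$ and to $\supp\nu^1$ lie in disjoint sets at time $t$. Apply $(*)$ to the marginals of $\sigma^0$, and let $\hat\pi^0\ne0$ be the part of the plan that is absolutely continuous at time $t$. Its initial marginal is $\theta\mu$, with $0\le\theta\le1$. Construct $\hat\pi^1\ne0$ in the same way from the marginals of $\theta(x)\sigma^1$.

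Since $\sigma^0+\theta\sigma^1$ is optimal, so is $\hat\pi^0+\hat\pi^1$. Under this plan, the law of $(\gamma_0,\gamma_t)$ is an optimal coupling between absolutely continuous measures. It is not induced by a map, because the initial marginal of $\hat\pi^1$ is dominated by that of $\hat\pi^0$. This contradicts (c).

Applying this to the laws of $(\gamma_s,\gamma_t)$, with $t$ rational, proves (i). Uniqueness in (ii) follows by applying (i) to the mean of two plans. If $\mu_s$ charged a null set for some $s\in(0,1)$, a normalized restriction of $\pi$ would have bounded support, start in $\PP_b$, and be singular at time $s$. By uniqueness this contradicts $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
(II) Assume (a). By Lemma \ref{target}, a geodesic between absolutely continuous measures consists of absolutely continuous measures. So (b) is strong convexity. Moreover the curves of the plan are determined by their starting points, so $X$ is essentially non-branching. Conversely, strong convexity contains (b), and essentially non-branching $\mathrm{CD}(K,N)$ spaces satisfy (c) by \cite{CM}.

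(I) The entropy satisfies \eqref{Mc}, and the proof of (b)$\Rightarrow$(c) used only geodesics with bounded support. This gives one implication.

For the other, assume (a) and let $\pi$ be an optimal plan with compactly supported endpoints. Write $\mu_s=\rho_s\mm+\mu_s^\perp$ and choose a null set $Z_s$ carrying $\mu_s^\perp$. Put $r_s(\gamma)=\rho_s(\gamma_s)^{-1/N}$ if $\gamma_s\notin Z_s$, and $r_s(\gamma)=0$ otherwise. With $\Psi(0):=e'(\infty)$, we have $\EE(\mu_s)=\int\Psi(r_s)\,\d\pi$. By \eqref{Mc} it suffices to prove, for each $s\in(0,1)$,
\begin{equation}\label{point}
r_s\ge(1-s)r_0+sr_1\qquad\pi\text{-a.e.}
\end{equation}
For every $t\in[0,1]$, Lemma \ref{target}(i) shows that $\gamma\mapsto\gamma_t$ is essentially injective on $\{\gamma_t\notin Z_t\}$. So restricting $\pi$ to a Borel set $G$, without normalizing, does not change $r_t$ on $G$.

If $G\subset\{r_0>0,\ r_1>0\}$, then $\pi|_G$ is the only optimal plan between its endpoints. Inequality \eqref{CDN} with $K=0$ then reads $\int_Gr_s\,\d\pi\ge\int_G((1-s)r_0+sr_1)\,\d\pi$. This proves \eqref{point} where $r_0$ and $r_1$ are both positive. On $\{r_0>0=r_1\}$, Lemma \ref{target}(ii) allows us to use the case just proved on $[0,t]$, for $s<t<1$. We get $r_s\ge(1-s/t)r_0$, and let $t\uparrow1$. The case $r_1>0=r_0$ is symmetric, and the case $r_0=r_1=0$ is trivial.
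\end{proof}

\paragraph{An infinite-dimensional example.}
We use a norm whose only flat direction is invisible to the measure.

\begin{proof}[Proof of Theorem \ref{example}]
In the Hilbert space $(\ell^2,|\cdot|)$ consider the compact set $X=\prod_{n\ge1}[-2^{-n},2^{-n}]$. Let $\mm$ be the product of the probability measures with densities proportional to $\exp(-8^n|x_n|)$. Since $\int|x_n|\,\d\mm\le8^{-n}$, the linear space
\[
L:=\Big\{x:\ \sum_n2^n|x_n|<\infty\Big\}
\]
has full measure, and $A:=\{x:|x_n|\le2^{-n-1}\ \forall n\}$ has measure at least $1/3$. Put
\[
z=(1,0,0,\dots),\qquad v=(0,2^{-2},2^{-3},\dots)\notin L.
\]
Let $\sfd$ be induced by the norm $\|\cdot\|$ whose unit ball is the Minkowski sum $\{|x|\le1\}+[-v,v]$. Every segment on its unit sphere is parallel to $v$. Hence the norm is strictly convex on $L$.

\emph{The curvature condition.} A finite-dimensional normed space with Lebesgue measure satisfies $\mathrm{CD}(0,\infty)$, see the concluding chapter of \cite{V}. If the norm is strictly convex, geodesics are segments, and the condition persists on convex subsets with log-concave weights. Apply this to the first $n$ coordinates, with the norm $\|\cdot\|+\frac1n|\cdot|$. These spaces converge to $X$ in the measured Gromov-Hausdorff sense. So $X$ satisfies $\mathrm{CD}(0,\infty)$, by stability \cite{St,LV}.

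\emph{The Laplacian.} By Theorem \ref{main} it is enough to check (c), which we do as in \cite{G12}. An optimal plan with absolutely continuous marginals is concentrated on geodesics that lie in $L$ at all rational times. These are straight segments.

Suppose there is a splitting with $\nu^j\in\PP_b$. Define $\pi$, $I$ and, for any $s\in(0,1)$, the glued plan $\check\pi$ as in the proof of (b)$\Rightarrow$(c). Under $\check\pi$, the velocities before and after time $s$ are equal, and they are conditionally independent given $\gamma_s$. So the velocity is a function of $\gamma_s$, under $\check\pi$ and hence under $\pi$. The same is then true of $\gamma_1$. Thus $\mu_s^0\perp\mu_s^1$ and $I(s)=\log2$. On the other hand, \eqref{conv} for $\mu_s^j$ and the lower semicontinuity of $\Ent(\mu_s)$ give $\limsup_{s\downarrow0}I(s)\le0$. This contradiction proves (c).

\emph{The singular geodesic.} Let $\mu_0=\mm|_A/\mm(A)$, and let $\mu_s$ be its translate by
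\[
\tfrac14\big(sz+\min(s,1-s)\,v\big).
\]
These measures are supported in $X$, and $\mu_0,\mu_1$ have bounded densities. From $\|z\pm v\|\le1$ we get $W_2(\mu_r,\mu_s)\le|r-s|/4$. Equality holds because $\|x\|\ge|x_1|$. So $(\mu_s)$ is a geodesic. For $0<s<1$, the measure $\mu_s$ is concentrated on a coset of $L$ different from $L$, and is therefore singular.
\end{proof}

\begin{remark}\label{corner}
In this example, a linear function $u=\langle p,\cdot\rangle$ has $|Du|$ equal to the dual norm $|p|+|\langle p,v\rangle|$. The lower bound follows by testing along translations by finitely supported vectors. Hence $t\mapsto\Ch(\langle z+tv,\cdot\rangle)$ has a corner at $t=0$. So (a) is strictly weaker than infinitesimal strict convexity, which cannot take its place in the equivalence of Theorem \ref{main}.
\end{remark}

\begin{thebibliography}{99}\small
\bibitem{AGMR} L. Ambrosio, N. Gigli, A. Mondino, T. Rajala, \emph{Riemannian Ricci curvature lower bounds in metric measure spaces with $\sigma$-finite measure}, Trans. Amer. Math. Soc. 367 (2015).
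\bibitem{AGS1} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Calculus and heat flow in metric measure spaces and applications to spaces with Ricci bounds from below}, Invent. Math. 195 (2014).
\bibitem{AGS2} L. Ambrosio, N. Gigli, G. Savar\'e, \emph{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J. 163 (2014).
\bibitem{AMS} L. Ambrosio, A. Mondino, G. Savar\'e, \emph{Nonlinear diffusion equations and curvature conditions in metric measure spaces}, Mem. Amer. Math. Soc. 262 (2019).
\bibitem{BS} H. Brezis, W. Strauss, \emph{Semi-linear second-order elliptic equations in $L^1$}, J. Math. Soc. Japan 25 (1973).
\bibitem{CM} F. Cavalletti, A. Mondino, \emph{Optimal maps in essentially non-branching spaces}, Commun. Contemp. Math. 19 (2017).
\bibitem{CMS} D. Cordero-Erausquin, R. McCann, M. Schmuckenschl\"ager, \emph{A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb}, Invent. Math. 146 (2001).
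\bibitem{DS} S. Daneri, G. Savar\'e, \emph{Eulerian calculus for the displacement convexity in the Wasserstein distance}, SIAM J. Math. Anal. 40 (2008).
\bibitem{DMSV} G. De Philippis, A. M\'esz\'aros, F. Santambrogio, B. Velichkov, \emph{BV estimates in optimal transportation and applications}, Arch. Ration. Mech. Anal. 219 (2016).
\bibitem{EKS} M. Erbar, K. Kuwada, K.-T. Sturm, \emph{On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces}, Invent. Math. 201 (2015).
\bibitem{F} K. Fan, \emph{Minimax theorems}, Proc. Nat. Acad. Sci. USA 39 (1953).
\bibitem{FV} A. Figalli, C. Villani, \emph{Strong displacement convexity on Riemannian manifolds}, Math. Z. 257 (2007).
\bibitem{G12} N. Gigli, \emph{Optimal maps in non branching spaces with Ricci curvature bounded from below}, Geom. Funct. Anal. 22 (2012).
\bibitem{G15} N. Gigli, \emph{On the differential structure of metric measure spaces and applications}, Mem. Amer. Math. Soc. 236 (2015).
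\bibitem{G18} N. Gigli, \emph{Nonsmooth differential geometry}, Mem. Amer. Math. Soc. 251 (2018).
\bibitem{GM} N. Gigli, S. Mosconi, \emph{The abstract Lewy-Stampacchia inequality and applications}, J. Math. Pures Appl. 104 (2015).
\bibitem{L} S. Lisini, \emph{Characterization of absolutely continuous curves in Wasserstein spaces}, Calc. Var. Partial Differential Equations 28 (2007).
\bibitem{LV} J. Lott, C. Villani, \emph{Ricci curvature for metric-measure spaces via optimal transport}, Ann. of Math. 169 (2009).
\bibitem{Mc} R. McCann, \emph{A convexity principle for interacting gases}, Adv. Math. 128 (1997).
\bibitem{O} S. Ohta, \emph{Finsler interpolation inequalities}, Calc. Var. Partial Differential Equations 36 (2009).
\bibitem{RS} T. Rajala, K.-T. Sturm, \emph{Non-branching geodesics and optimal maps in strong $CD(K,\infty)$-spaces}, Calc. Var. Partial Differential Equations 50 (2014).
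\bibitem{vRS} M.-K. von Renesse, K.-T. Sturm, \emph{Transport inequalities, gradient estimates, entropy, and Ricci curvature}, Comm. Pure Appl. Math. 58 (2005).
\bibitem{St} K.-T. Sturm, \emph{On the geometry of metric measure spaces I, II}, Acta Math. 196 (2006).
\bibitem{V} C. Villani, \emph{Optimal Transport, Old and New}, Springer, 2009.
\end{thebibliography}
\end{document}
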